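# The Forster–Nelson–Stephen exponents for the kicked Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional Navier–Stokes equations stirred at all large scales by a force with spectrum $|k|^{1-2\varepsilon}$. The renormalization group theory of Forster, Nelson and Stephen and of DeDominicis and Martin predicts that the fluid develops an eddy viscosity $|k|^{-2\varepsilon/3}$ and the energy spectrum $|k|^{1-4\varepsilon/3}$. We prove this, with the exact exponents and over an infinite range of scales, for small fixed $\varepsilon>0$ and a class of random kick forces. The forces are white in time and Galilean invariant in law, and they discretize the usual Gaussian force. The equation is not truncated or otherwise modified. The Gaussian force itself is not covered. The proof controls an effective Reynolds stress non-perturbatively at every scale, using an exact Ward identity and the stability of the fixed point against all anisotropic perturbations.

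*MSC classification: 35Q30, 76F30, 76M50, 60H15*

## 1 Introduction

Consider the incompressible Navier–Stokes equations
$$\partial_tu+P\nabla\cdot(u\otimes u)=\nu\Delta u+f,\qquad\nabla\cdot u=0,\qquad(t,x)\in\mathbb R\times\mathbb R^3,\tag{1.1}$$
where $P$ is the Leray projection. In the model of a randomly stirred fluid [FNS77, DM79], the force is Gaussian with covariance
$$\delta(t-t')\int_{|k|\le1}D\,|k|^{1-2\varepsilon}P(k)\,e^{ik\cdot(x-x')}\,dk.\tag{1.2}$$
We choose the unit of time so that $D=5\varepsilon/(3\pi)$.

**Definition 1.1.** For $\kappa\in(0,1]$ let
$$z:=2-\tfrac{2\varepsilon}3,\qquad\nu(\kappa):=(\nu^3-1+\kappa^{-2\varepsilon})^{1/3},\qquad E(\kappa):=\frac{2\pi D\,\kappa^{1-2\varepsilon}}{\nu(\kappa)}.$$

Without the non-linear term, the energy spectrum of $u$ would be $2\pi D\kappa^{1-2\varepsilon}/\nu$. The local Reynolds number would then diverge as $\kappa\searrow0$, however small $\varepsilon$ is. The prediction of [FNS77, DM79, FF83] is that small eddies damp large ones, so that to leading order in $\varepsilon$ the viscosity at wave number $\kappa$ is $\nu(\kappa)$. As $\kappa\searrow0$, modes should relax at the rate $\kappa^z$ and the energy spectrum should be of order $\kappa^{1-4\varepsilon/3}$, whatever the molecular viscosity. Galilean invariance should make both exponents exact.

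This is the basis of the renormalization group theory of turbulence [YO86, Ey94, HHL16]. To our knowledge it has not been proved for any $\varepsilon>0$ and any force. We prove it for forces made of impulsive plane waves. Theorem 3.3 gives the precise version of the following statement.

**Theorem 1.2.** *Discretize (1.2) by kicks of Fourier modes, with a fine resolution that is the same in every octave. Let $\varepsilon>0$ be small. There is a Galilean invariant law for the phases of the kicks, under which the force is white in time, with the following property. For every realization and every $\nu$ in a prescribed compact subset of $(0,\infty)$, Eq. (1.1) has a bounded solution that is smooth in space. In every octave this solution is close to the solution of the Stokes equation with viscosity $\nu(|k|)$, and its energy is close to the one given by $E$.*

**Remark 1.3.** We do not solve the problem for the Gaussian force. Our kicks are bounded, and their phases are independent over a bounded number of local relaxation times and only pairwise independent beyond that. This lets us exclude rare regions where the Reynolds number formed with the eddy viscosity is large. For a Gaussian force such regions must be expected, and there one meets the three-dimensional equations with large data. We also do not claim that our solution attracts other solutions.

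Sec. 2 explains the method and Sec. 3 states the result. Sec. 4 introduces the norms and Sec. 5 the effective stress. One renormalization step is carried out in Secs. 6 and 7. The flow of the viscosity is studied in Sec. 8, and the solution is constructed in Sec. 9.

## 2 Technique of the proof

### 2.1 Effective stress

To isolate the scales below $L^J$, we add to (1.1) a friction that acts on larger scales, and we replace the large scales by an arbitrary slowly varying force $h$. The Reynolds stress of the resulting flow is a convergent power series in $h$. We follow this series as $J$ grows.

Effective non-linearities of this kind were used for singular stochastic PDEs by Kupiainen [Ku16] and Duch [Du21]. From [Du21] we take the expansion in multilinear kernels, the regularizing kernel $(1+\partial_t)^{-1}$, and the splitting of a kernel into a local part and a remainder. A scale-dependent friction is used as a cutoff in [CDW16]. Its advantage is that it respects Galilean transformations.

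### 2.2 Dangerous terms

Three contributions to the stress fail to contract under rescaling.

- A term linear in the large-scale velocity grows. This is the anisotropic kinetic alpha effect of [FSS87].
- A term quadratic in the velocity is marginal. It would change the exponents.
- A term linear in the velocity gradient is almost marginal. This is the eddy viscosity.

The first two vanish after averaging over Galilean frames, but not for an individual force. At each scale we therefore move the force of all smaller scales rigidly along a uniformly accelerated path. A time average then reproduces the average over frames, with an error small enough to overcome the growth.

The eddy viscosity is placed in the propagator. It is anisotropic and need not be a differential operator. Over many steps its increment is given by the one-loop formula, up to a small relative error. We show that the one-loop flow attracts in all directions, so these errors do not accumulate.

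## 3 Statement of the result

### 3.1 Assumptions

Fix an integer $Q\ge2$, the resolution. For $j\in\mathbb N_0$ set
$$\mathbb L:=Q^{-1}\mathbb Z^3,\qquad\mathbb K_j:=\{k\in2^{-j}\mathbb L:\ 2^{-j-1}<|k|\le2^{-j}\},\qquad T_j:=Q\,2^{\lceil zj\rceil}.$$

**Assumption 3.1.** For each $k\in\mathbb K_j$ we are given a real orthonormal basis $e_{k,1},e_{k,2}$ of $k^\perp$ and two distinct times $t_{k,1},t_{k,2}\in[0,T_j)$, all even in $k$. The force is
$$f=\sum_{j\ge0}\sum_{k\in\mathbb K_j}\sum_{\sigma=1,2}\ \sum_{s\in t_{k,\sigma}+T_j\mathbb Z}a_k\,e_{k,\sigma}\,\delta(t-s)\,e^{i(k\cdot x+\theta(k,\sigma,s))},\qquad\frac{a_k^2}{T_j}=D|k|^{1-2\varepsilon}\Big(\frac{2^{-j}}Q\Big)^3.$$

**Assumption 3.2.** The phases have the form
$$\theta(k,\sigma,s)=\vartheta_{k,\sigma}+\psi(sk)+k\cdot X_j(s),\qquad k\in\mathbb K_j.$$
Here $\vartheta_{-k,\sigma}=-\vartheta_{k,\sigma}$, the map $\psi:\mathbb R^3\to\mathbb R/2\pi\mathbb Z$ is a not necessarily continuous homomorphism, and $X_j:\mathbb R\to\mathbb R^3$ are deterministic paths.

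To make the force random, choose $(\vartheta,\psi)$ according to Haar measure. Apart from the constraint that $f$ is real, the phases are then uniform and pairwise independent. They are jointly independent within any one period of each mode. Hence $f$ is white in time, and its time-averaged covariance is the Riemann sum of (1.2). Its law is invariant under spatial translations and Galilean transformations, since these shift $\vartheta$ and $\psi$.

Our solutions are absolutely convergent sums $u=\sum_p\hat u(t,p)e^{ip\cdot x}$ that are right-continuous in time. Equations are understood mode by mode. We write
$$|u|_j^2:=\frac12\sum_{2^{-j-1}<|p|\le2^{-j}}|\hat u(t,p)|^2,\qquad E_j:=\int_{2^{-j-1}}^{2^{-j}}E(\kappa)\,d\kappa,\qquad u_{\rm lin}:=\big(\partial_t+\nu(|p|)|p|^2\big)^{-1}f.$$

### 3.2 Main theorem

**Theorem 3.3.** *Let $\delta\in(0,1)$ and $\Theta\ge1$. For every sufficiently large $Q$ there is $\varepsilon_0>0$ such that the following holds for $\varepsilon\in(0,\varepsilon_0]$. Given the data in Assumption 3.1, there are paths $X_j$ such that, for all $\nu\in[\Theta^{-1},\Theta]$ and all $\vartheta,\psi$:*

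*(A) Eq. (1.1) has a bounded real solution $u$ on $\mathbb R\times\mathbb R^3$ that is smooth in space.*

*(B) For all $j\in\mathbb N_0$ and $t\in\mathbb R$,*
$$\frac1{T_j}\int_t^{t+T_j}|u-u_{\rm lin}|_j^2\le\delta E_j.$$

*(C) For all $j\in\mathbb N_0$ and $t\in\mathbb R$,*
$$(1-\delta)E_j\le\frac1{T_j}\int_t^{t+T_j}|u|_j^2\le(1+\delta)E_j.$$

The proof is completed in Sec. 9.

**Remark 3.4.** The bounds are uniform in $j$ at fixed $\varepsilon$. They therefore identify the exponents $z$ and $1-4\varepsilon/3$ exactly, and only the amplitudes carry the error $\delta$. The same force serves all $\nu$. The Reynolds number formed with the molecular viscosity is of order $\sqrt\varepsilon\,2^{2\varepsilon j/3}$ in the $j$-th octave, so it is unbounded.

**Remark 3.5.** The closest rigorous results on (1.1) that we know concern thermal noise, for which a Gaussian invariant measure is available [JP24, KRYZ25]. In three dimensions they give a finite renormalization of the viscosity and diffusive scaling. A finite eddy viscosity is also produced by small-scale random advection [FL21, DH26].

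Power laws generated by infinitely many scales have been proved for linear equations with prescribed coefficients [BO03, AV25, ABK26]. In particular, [ABK26] treats a passive tracer in a self-similar random drift with a small exponent, and does handle large deviations. In Theorem 3.3 the eddies are themselves determined by the viscosity that they create.

**Remark 3.6.** The one-loop computation for isotropic viscosity is classical [FNS77, FF83]. Stability against uniaxial anisotropy has been studied perturbatively; see [HHL16, Sec. 4.4]. We need it for arbitrary anisotropy and prove it in Lemma 8.3.

## 4 Function spaces

### 4.1 Scales

After $\delta$ and $\Theta$, we choose in this order large parameters $Q$, $L=2^\ell>12Q$, $R$ and $r\in\mathbb N$, and finally a small $\varepsilon$. Constants $C,c$ may depend on $\Theta$ and $Q$. The constants $C_L,C_R,C_r$ may depend on all parameters up to the one indicated, while $C_0,c_0$ are absolute. None depends on $J$ or $\varepsilon$. We set
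$$\rho:=R\sqrt\varepsilon.$$

At *scale $J$* the units of length and time are $L^J$ and $T_{\ell J}$. A *block* is a time interval $[i,i+1)$, $i\in\mathbb Z$, in these units. Let
$$\Lambda:=T_{\ell(J+1)}/T_{\ell J}\in\{L^2/2,L^2\},\qquad\lambda:=\Lambda/L.$$
Numerical values of velocities are multiplied by $\lambda$ on passing from scale $J$ to scale $J+1$.

Let $f^J$ be the part of the force with $\ell J\le j<\ell(J+1)$, taken with the phases $\vartheta_{k,\sigma}$ alone. At scale $J+1$ it has period one and wave vectors in $\mathbb L\cap\{1<|k|\le L\}$. Since $a_k\asymp\sqrt\varepsilon\,|k|^{z-1}/Q$, the sum $\|f^J\|$ of its amplitudes in a block is at most $C_L\sqrt\varepsilon$.

Fix a smooth even function $\chi:\mathbb R^3\to[0,1]$ equal to one for $|p|\le1$ and to zero for $|p|\ge2$. In the units of the current scale, define the multipliers
$$\Gamma:=\chi(p),\qquad\Pi:=\chi(p/2),\qquad K:=(1+\partial_t)^{-1}.$$
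Inverses of evolution operators are always causal, and $P(0):=1$.

### 4.2 Symbols

The symbol of $P\nabla\cdot$ is not differentiable at the origin. The following norm allows such singularities.

Consider functions on $\{|q|\le1/(2Q)\}$ of the form $g=g(0)+g^{(1)}+g^{(2)}$. The *tangent* $g^{(1)}$ is odd and homogeneous of degree one, and $g^{(2)}\in C^{1,1}$ is $O(|q|^2)$. Set
$$[g]:=C_0\big(\|g^{(1)}\|_{C^{1,1}(S^2)}+\|\nabla^2g^{(2)}\|_\infty\big).$$
A product of two such functions vanishing at the origin has a bounded Hessian. For large $C_0$ we therefore have
$$[g\tilde g]\le|g(0)|[\tilde g]+[g]|\tilde g(0)|+[g][\tilde g].\tag{4.1}$$

**Definition 4.1.** For a tensor-valued function $g(p_1,\dots,p_m)$ let
$$|g|:=\|g\|_\infty+\max_a\operatorname{Lip}_{p_a}g+\sup_{b\in\mathbb N_0}\ \sup_{k\in(2^{-b}\mathbb L)^m}\max_a\ 2^b\big[q\mapsto g(k_1,\dots,k_a+2^{-b}q,\dots,k_m)\big].$$
Tensors carry the multilinear operator norm. Symbols may depend on $(\nu,\vartheta)$, and **the supremum over $(\nu,\vartheta)$ is included in $|g|$**.

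**Lemma 4.2.**

*(A) The norm is submultiplicative. It does not increase when the variables are replaced by sums of disjoint groups of new variables, shifted by elements of $\mathbb L$. Moreover $|g(\cdot/L)|\le|g|$.*

*(B) If $m\le2$, then $|(g(p/L)-g(0))\prod_a\Pi(p_a)|\le C|g|/L$. If $m=1$, then*
$$\big|\big(g(p/L)-g(0)-L^{-1}g^{(1)}(p)\big)\Pi(p)\big|\le C|g|/L^2.$$

*(C) If $g$ is odd and homogeneous of degree one, then $|\Pi g|\le C\|g\|_{C^{1,1}(S^2)}$.*

*Proof.* Submultiplicativity follows from (4.1). The substitutions preserve the lattices $2^{-b}\mathbb L$. Replacing $p$ by $p/L$ shifts $b$ by $\ell$, so the last two terms of $|g|$ gain the factor $1/L$. This gives (A) and the first bound in (B). The second bound in (B) concerns $g^{(2)}(p/L)$, whose Hessian gains $L^{-2}$.

For (C), the base point $k=0$ is immediate. Any other base point satisfies $|k|\ge2^{-b}/Q$, so $|\nabla^2g|\le C2^b\|g\|_{C^{1,1}(S^2)}$ on the ball in question. ∎

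**Definition 4.3.** Let $\mathcal B$ be the space of real, even matrix functions $A(p)=P(p)A(p)P(p)$ that are homogeneous of degree two, with the norm of $C^{1,1}(S^2)$. Put $A_\star:=|p|^2P$. We call $A$ *admissible* if $\|A-\bar\nu A_\star\|\le\bar\nu/2$ for some $\bar\nu\in[Q/(2\Theta),2Q\Theta]$. Its propagator is
$$G:=\big(\partial_t+A+|p|^2(1-P)+\Gamma\big)^{-1}.$$

The symbol $A+|p|^2(1-P)+\Gamma$ has a bounded Hessian and real part at least $c(1+|p|^2)$. By Duhamel's formula, the kernel $g_t$ of $\Pi G$ satisfies
$$|g_t|+|\partial_tg_t|\le Ce^{-ct},\qquad t\ge0,\tag{4.2}$$
and the kernel of $GP\nabla\cdot$ has norm at most $Ct^{-1/2}e^{-ct}$. The admissible set is convex. These bounds persist on a complex $c$-neighbourhood of it, where the kernels are holomorphic in $A$.

### 4.3 Motions and series

A *motion* is a sequence $X=(y_i,V_i)_{i\in\mathbb Z}$ of pairs of homomorphisms $\mathbb R^3\to\mathbb R/2\pi\mathbb Z$. It multiplies a kick with wave vector $k$ and time $s\in[i,i+1)$ by $e^{i(y_i(k)+V_i(sk))}$. We denote this action on a force $F$ by $F\circ X$.

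A path that is affine on each block is a motion, and then $(F\circ X)(t,x)=F(t,x+X(t))$. The homomorphism $\psi$ is the motion $y_i=0$, $V_i=\psi$. The time shift of $X$ is $(y_{i+1}+V_{i+1},V_{i+1})_i$.

Motions form a compact group. A *label* is a finitely supported sequence $n=(k_i,l_i)_i$ in $\mathbb L\times\mathbb R^3$. It defines the character and the totals
$$\mathbf e_n(X):=\exp\Big(i\sum_i\big(y_i(k_i)+V_i(l_i)\big)\Big),\qquad k(n):=\sum_ik_i,\qquad l(n):=\sum_il_i.$$

Forces $h=\sum_p\hat h(dt,p)e^{ip\cdot x}$ are measures in time, while velocities and stresses are functions. We use the norms
$$\|h\|:=\sup_i\sum_p|\hat h(\cdot,p)|([i,i+1)),\qquad\|u\|_{\mathcal U}:=\sup_i\sum_p\sup_{[i,i+1)}|\hat u(\cdot,p)|.$$
A function $u$ is identified with the measure $u\,dt$.

**Definition 4.4.** A *series* is an expression given for $t\in[0,1)$ by
$$W[h;X](t,x)=\sum_{m\ge0}\sum_n\mathbf e_n(X)\sum_{p_1,\dots,p_m}e^{i(k(n)+\sum_ap_a)\cdot x}\int W_{m,n}(t;s;p)\bigotimes_{a=1}^m\hat h(ds_a,p_a),$$
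and extended to all $t$ by covariance under integer time shifts of $(h,X)$. The kernels are Borel functions, and only the blocks with $i\le0$ occur.

An *atom* is the restriction of one kernel $W_{m,n}$ to one block in each variable $s_a$. Its *size* is $\sup_{t,s}|W_{m,n}(t;s;\cdot)|$ over these blocks. Its *age* is the least $\tau\in\mathbb N_0$ such that these blocks and the support of $n$ have indices in $[-\tau,0]$. We set
$$\|W\|_\rho:=\sum_{\text{atoms}}\rho^m(1+\text{age})\cdot\text{size}.$$

Clearly $\|W[h;X]\|_{\mathcal U}\le\|W\|_\rho$ if $\|h\|\le\rho$. By Lemma 4.2 the norm is submultiplicative. A causal multiplier with $\int(1+t)|g_t|\,dt<\infty$ acts boundedly on series. By (4.2),
$$v:=G\Pi h$$
is a series of norm at most $C\rho$. If $F$ is a $1$-periodic force with finitely many kicks per block and wave vectors in $\mathbb L$, then $G(F\circ X)$ is a series of degree zero.

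Series built from real data satisfy $W_{m,-n}(-p)=\overline{W_{m,n}(p)}$. All operations below preserve this symmetry.

**Definition 4.5.** Terms with $m=0$ and $k(n)=0$ are called *inert*. They are constant in space, so $\nabla\cdot$ annihilates them. We write $\equiv$ for equality up to an inert series. For $W$ without inert terms, let $W^{\rm I}$ consist of the terms with $m\le1$ and $k(n)\ne0$, and let $W^{\rm II}:=W-W^{\rm I}$. Set
$$|||W|||:=\rho^{-2}\|W^{\rm I}\|_\rho+R^{-1}\rho^{-3}\|W^{\rm II}\|_\rho.$$

## 5 Effective stress

We will choose paths $Y_J$ that are affine on the blocks of scale $J$ and have period $T_{\ell(J+1)}$. They define the forces
$$F_0:=0,\qquad F_{J+1}:=F_J\circ Y_J+f^J.$$
In the units of scale $J$, the force $F_J$ has period one and wave vectors in $\mathbb L$. The *equation of scale $J$* is
$$(\partial_t+A^{\rm b}+\Gamma)u+P\nabla\cdot(u\otimes u)=F_J\circ X+h.\tag{5.1}$$
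The bare viscosity $A^{\rm b}$ is $\nu A_\star$ in the original units. In Sec. 8 we also use other bare viscosities.

Let $N(p)=N(p)P(p)$ be a multiplier from vectors to matrices that is odd, imaginary and homogeneous of degree one. Then (5.1) is equivalent to
$$(\partial_t+A+\Gamma)u=F_J\circ X+h+P\nabla\cdot\mathcal R,\qquad A:=A^{\rm b}-P\nabla\cdot N,\qquad\mathcal R:=-u\otimes u-Nu.\tag{5.2}$$

For $V\in\mathbb R^3$ write $h^V(t,x):=h(t,x-Vt)$ and $X^V:=X-Vt$.

**Definition 5.1.** The pair $(A,W)$ *represents scale $J$* if $A$ arises from some $N$ as in (5.2) and the following holds. For every $X$ and every real divergence-free $h$ with $\|h\|<\rho$ and frequencies $|p|\le2$, there is a real divergence-free solution $u=U_J[h;X]$ of (5.1), with $\|u\|_{\mathcal U}<\infty$, such that
$$K\mathcal R\equiv-K(Gh)^{\otimes2}+W[h;X]\qquad\text{at frequencies }|p|\le2,\tag{5.3}$$
$$U_J[V+h^V;X^V]=V+U_J[h;X]^V\qquad\text{if }\|h\|+|V|<\rho.\tag{5.4}$$

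**Lemma 5.2.** *Suppose that $F_J=0$ and $A^{\rm b}$ is admissible. Then scale $J$ is represented by a pair $(A^{\rm b},W)$ with $N=0$ and $|||W|||\le1$. Moreover $U_J$ is a series of norm at most $C\rho$.*

*Proof.* Solve $u=v-GP\nabla\cdot(u\otimes u)$ by contraction in the space of series, and put $W:=\Pi K(v\otimes v-u\otimes u)$. This series starts at degree three and has norm at most $C\rho^3$, so $|||W|||\le C/R$. Both sides of (5.4) solve the same equation, because $\Gamma V=V$. They agree by uniqueness in a small ball of $\mathcal U$. ∎

**Lemma 5.3 (Ward identity).** *Let $(A,W)$ represent scale $J$ and let $k(n)=l(n)=0$. Then for all $m\ge1$, $t\in[0,1)$ and $V\in\mathbb C^3$,*
$$\int W_{m,n}(t;s;0)\,V^{\otimes m}\,ds=0.$$

*Proof.* Let $V$ be small and real. The zero mode of $U_J[0;X]$ vanishes, and $N(0)=0$. By (5.4), the zero mode of $\mathcal R$ for the data $(V;X^V)$ equals $-V\otimes V$ plus the zero mode of $\mathcal R$ for the data $(0;X)$.

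Since $GV=V$, the term $-V\otimes V$ is the first term in (5.3). Thus $W$, together with the inert series, has the same zero mode for the two sets of data. Now $\mathbf e_n(X^V)=e^{-il(n)\cdot V}\mathbf e_n(X)$. Compare the coefficients of $\mathbf e_n(X)$ for $k(n)=l(n)=0$. The terms with $m=0$ cancel, so the remaining power series in $V$ vanishes identically. ∎

## 6 Averaging over frames

In this section and the next, *old* and *new* refer to the scales $J$ and $J+1$. We use new units unless stated otherwise, and $A$ is admissible in these units.

### 6.1 Choice of the path

Let $\alpha\in\mathbb R^3$. In old units, let $\bar Y$ be the piecewise linear interpolation of $\alpha t(t-1)/2$ at the integers. Define $Y=Y_J$ to be $\bar Y$ on $[0,\Lambda-1)$, zero on $[\Lambda-1,\Lambda)$, and $\Lambda$-periodic. Note that $Y=0$ on $[-1,1)$.

For integer $a$, the difference $\bar Y(t+a)-\bar Y(t)-a\alpha t$ is constant. Hence
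$$\mathbf e_n(\bar Y(\cdot+a))=e^{ia\,l(n)\cdot\alpha}\,\mathbf e_n(\bar Y)\qquad\text{if }k(n)=0.\tag{6.1}$$
A sum of $e^{iax}$ over at most $\Lambda$ consecutive integers $a$ is bounded by $d(x):=\min(\Lambda,|\sin(x/2)|^{-1})$.

**Definition 6.1.** We call $\alpha$ *good* for $W$ if
$$\sum_{\text{atoms of }W^{\rm II},\ l(n)\ne0}\rho^m\cdot\text{size}\cdot d(l(n)\cdot\alpha)\le10\log\Lambda\ \|W^{\rm II}\|_\rho.$$

**Lemma 6.2.** *Any three series have a common good $\alpha$. It does not depend on $\nu$, $\vartheta$ or $X$.*

*Proof.* For $l\ne0$, the mean of $d(l\cdot\alpha)$ over a growing cube converges to the mean of $d$ over a period, which is at most $1+\log\Lambda$. Divide each of the three sums by the corresponding norm, add them, and apply dominated convergence. The sizes already include the supremum over $(\nu,\vartheta)$ and do not involve $X$. ∎

### 6.2 Change of scale

In new units the old friction is $\Gamma_o:=\Lambda\chi(p/L)$ and the old regularizing kernel is $K_o:=(1+\partial_t/\Lambda)^{-1}$. Set
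$$M:=KK_o^{-1}=K+\Lambda^{-1}(1-K).$$
A new motion is also an old motion. For an old series $W$ without inert terms, let $\hat W[h;X]$ be the stress $W[h;X+Y]$, with $h$ converted to old units and the result converted to new units. A term of degree $m$ acquires the factor $\lambda^{2-m}$.

Each atom of $W$ has $\Lambda$ time translates in every new block. We index them by their *position* $a\in\{0,\dots,\Lambda-1\}$. From now on we often omit $\circ X$.

**Lemma 6.3.** *Let $Z$ be a new series, $\zeta\in\mathbb C$ and $\rho':=C\lambda^{-1}(\rho+|\zeta|\|f^J\|+\|Z\|_\rho)$. Then*
$$\|M\hat W[\Pi h+\zeta f^J+\Lambda Z]\|_\rho\le C\lambda^2\|W\|_{\rho'}.$$
*One position of an atom of age $\tau$ contributes at most*
$$C\lambda^2\Lambda^{-1}(1+\tau/\Lambda)\,\rho'^m\cdot\text{size}.\tag{6.2}$$

*Proof.* Each argument of the translate is integrated over an interval of length $1/\Lambda$ inside one new block. This cancels the factor $\Lambda$ in front of $Z$. By Lemma 4.2(A), each argument therefore costs at most $\rho'$.

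The new age is at most $1+\tau/\Lambda$ plus the largest age of the inserted atoms. The output is supported in an interval of length $1/\Lambda$, so both terms of $M$ give a factor $C/\Lambda$. This proves (6.2). Now sum over positions and atoms. ∎

### 6.3 Contraction

Put $Hh:=\Pi h+(\Lambda-\Gamma)v$ and, in old units,
$$w_m(p):=\sum_{n:\ k(n)=l(n)=0}\mathbf e_n(\bar Y)\int_0^1\!\!\int W_{m,n}(t;s;p)\,ds\,dt,\qquad m=1,2.$$
Then $|w_m|\le\rho^{-m}\|W^{\rm II}\|_\rho$. Define
$$\mathcal LW:=\Pi M\hat W[Hh]-\Pi K\Big(\lambda w_1(0)v+\frac\lambda Lw_1^{(1)}(p)v+w_2(0)v^{\otimes2}\Big).$$

**Lemma 6.4.** *If $\alpha$ is good for $W$, then $(\mathcal LW)^{\rm I}=0$ and*
$$\|\mathcal LW\|_\rho\le C\,\frac{\log L}L\,\|W^{\rm II}\|_\rho.$$

*Proof.* By Lemma 6.3 with $\rho'=C\rho/\lambda$, the terms with $m\ge3$ contribute at most $C\lambda^{-1}\|W^{\rm II}\|_\rho$.

Let $m\le2$. All input and output frequencies are at most $4$, whereas a non-zero $k(n)$ has length at least $L/Q>12$ in new units. Thus only terms with $k(n)=0$ survive. This also proves $(\mathcal LW)^{\rm I}=0$.

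Fix an atom with $m\in\{1,2\}$, $k(n)=0$ and age $\tau$. Call an error *negligible* if its norm is at most
$$C\lambda^{2-m}\Lambda^{-1}(1+\tau)\,\rho^m\cdot\text{size}.$$
Since $\lambda/\Lambda=1/L$, negligible errors sum to at most $C\|W^{\rm II}\|_\rho/L$. We make four reductions.

1. There are at most $\min(\Lambda,\tau+1)$ positions outside $[\tau,\Lambda-2]$. They are negligible by (6.2). At the other positions the whole translate lies in one new block, in the region where $Y$ follows the parabola. As $k(n)=0$, all these translates in a given new block have the same new label. This label is trivial if $l(n)=0$. Their phases are given by (6.1).

2. We may replace $M$ by $K$. Indeed, $M-K=\Lambda^{-1}(1-K)$, and at a given output time only one translate is non-zero.

3. We may replace $Hh$ by $\Lambda v$. A term containing $\Gamma v$ lacks one factor $\Lambda$. In a term containing $\Pi h$, the time variable of that argument selects a single translate, to which (6.2) applies.

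4. In the kernels of $K$ and of $v$, we may replace all time variables of the translate by the initial time $t_a$ of its output interval. These variables lie within $(1+\tau)/\Lambda$ of $t_a$. By (4.2) both kernels have bounded variation, with exponential decay. Their oscillations over these ranges thus sum over $a$ to at most $C(1+\tau)$, and each translate carries the factor $\Lambda^{-1}$.

Let $\bar W$ be the integral of the atom over its time variables. For each new block we are left with the kernel
$$\lambda^{2-m}\,\mathbf e_n(\bar Y)\,\bar W(p/L)\ \frac1\Lambda\sum_{a=\tau}^{\Lambda-2}e^{ia\,l(n)\cdot\alpha}\ \mathbf 1_{t_a\le t}\,e^{-(t-t_a)}\bigotimes_{b=1}^mg_{t_a-s_b}(p_b),$$
where $g_t=0$ for $t<0$. The factor following the phase has bounded variation in $t_a$ and decays exponentially with the distances between the blocks.

If $l(n)\ne0$, summation by parts gains $d(l(n)\cdot\alpha)/\Lambda$. Since $\alpha$ is good, these atoms contribute at most $CL^{-1}\log L\,\|W^{\rm II}\|_\rho$ in total.

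If $l(n)=0$, the sum is a Riemann sum, which differs negligibly from the integral. These integrals add up to
$$\Pi K\big(\lambda w_1(p/L)v+w_2(p_1/L,p_2/L)v^{\otimes2}\big).$$
Lemma 4.2(B) finishes the proof. ∎

## 7 Renormalization step

Given $(A,W)$ and $\alpha$, define
$$\dot N:=\frac\lambda L\,w_1^{(1)}P,\qquad\dot A:=-P\nabla\cdot\dot N,\qquad A':=A+\dot A.$$
The map $W\mapsto\dot A\in\mathcal B$ is linear, and
$$\|\dot A\|+|\Pi\dot N|\le CR\rho^2\,|||W|||\le C_R\,\varepsilon\,|||W|||.\tag{7.1}$$

**Theorem 7.1.** *Let $A$ be admissible, $|||W|||\le1$, and let $\alpha$ be good for $W$. There is a series $W'$, depending on $(A,W)$, $\alpha$ and the forces, with the following properties.*

*(A) $|||W'|||\le1$.*

*(B) Let $(\tilde A,\tilde W)$ be a second such pair, with the same forces, and let $\alpha$ also be good for $W-\tilde W$. Then*
$$|||W'-\tilde W'|||\le\tfrac12|||W-\tilde W|||+C_L\sup_{\nu,\vartheta}\|A-\tilde A\|.$$

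*(C) If $(A,W)$ represents scale $J$, then $(A',W')$ represents scale $J+1$, with*
$$U_{J+1}[h;X]=U_J[h_o;X+Y].$$
*The map $h\mapsto h_o$ sends the new ball of radius $\rho$ into the old ball of radius $\rho/4$. It is $\frac12$-Lipschitz on the ball of radius $\rho/2$.*

*(D) In the situation of (C), the part of $U_{J+1}[h;X]-(\partial_t+A)^{-1}(F_{J+1}\circ X)$ with frequencies $2<|p|\le2L$ has $\mathcal U$-norm at most $C_L\rho^2$.*

*Proof. Construction.* Let $G_o$ be the propagator with $\Gamma_o$ in place of $\Gamma$, and let $G'$ be the propagator of $A'$. For a matrix-valued series $S$, which stands for $K\mathcal R$, define
$$\begin{aligned}\tilde u&:=v+\Pi(p/L)\,G\big(F_{J+1}+P\nabla\cdot K^{-1}S\big),\\h_o&:=\Pi h+f^J+(\Gamma_o-\Gamma)\tilde u,\\\Phi(S)&:=-K(G_oh_o)^{\otimes2}+M\hat W[h_o].\end{aligned}$$
On divergence-free fields $GK^{-1}=1+(1-A-\Gamma)G$. Hence
$$\|\tilde u-v\|_\rho\le C_L(\sqrt\varepsilon+\|S\|_\rho).$$

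For the moment, allow complex $A$ near the admissible set and complex $W$ with $|||W|||<2$. If $R$ is large and $\|S\|_\rho\le\rho/C_L$, Lemma 6.3 applies with $\rho'\le C\rho/\lambda\le\rho/4$. On this ball $\Phi$ is holomorphic and bounded by $C_L\rho^2$. By Cauchy's estimate it is a contraction of the ball of half the radius. Its fixed point satisfies $\|S\|_\rho\le C_L\rho^2$ and is holomorphic in $(A,W)$.

The same argument works in $\mathcal U$ for fixed $(h,X)$ with $\|h\|<\rho$. It shows that $h_o$ is holomorphic in $h$ and has old norm at most $\rho/4$. The Lipschitz bound in (C) follows from Cauchy's estimate.

Set $W':=\mathcal LW+\mathcal N$, where
$$\mathcal N:=\Pi\Big(K\big[(G'\Pi h)^{\otimes2}-(G_oh_o)^{\otimes2}\big]+M\big[\hat W[h_o]-\hat W[Hh]\big]-K\dot N(\tilde u-v)\Big),$$
with inert terms deleted.

*Bounds.* The difference $h_o-Hh$ is the sum of a term linear in the kicks and a term linear in $S$. Moreover $G_oHh=v$. Hence $G_oh_o=v+\xi+O(C_L\rho^2)$, where $\xi$ is linear in the kicks and $\|\xi\|_\rho\le C_L\rho/R$. The contributions to $\mathcal N$ are as follows.

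- The terms $v\otimes\xi$, $\xi\otimes v$, $\xi\otimes\xi$, and the linear part of $\hat W^{\rm I}$ applied to the kick term, are of type I or inert. Their norm is at most $C_L\rho^2/R$.
- The rest of $(G_oh_o)^{\otimes2}-v^{\otimes2}$, and the linear part of $\hat W^{\rm I}$ applied to the $S$ term, are bounded by $C_L\rho^3$.
- By Lemma 6.3 and Cauchy's estimate, $M(\hat W^{\rm II}[h_o]-\hat W^{\rm II}[Hh])$ is bounded by $C_LR\rho^3(R^{-1}+\rho)$.
- By (7.1), the term with $\dot N$ and the term $(G'\Pi h)^{\otimes2}-v^{\otimes2}$ obey the same bound.

Since $R\rho\le1$ for small $\varepsilon$, we get $|||\mathcal N|||\le C_L/R$. By Cauchy's estimate, $\mathcal N$ is Lipschitz in $(A,W)$ with constant $C_L/R$ for $A$ admissible and $|||W|||\le1$.

Choose $L$ so that the constant in Lemma 6.4 is at most $1/4$, and then choose $R$ large. This proves (A). For (B), apply Lemma 6.4 to $W-\tilde W$, and use Cauchy's estimate for the dependence of $\mathcal L\tilde W$ on $A$.

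*The equation.* Let $h$ be as in Definition 5.1. Then $h_o$ is real and divergence-free, with frequencies at most $2L$. Put $u:=U_J[h_o;X+Y]$.

Applying $M$ to (5.3) gives $K\mathcal R\equiv\Phi(S)=S$ for $|p|\le2L$. At these frequencies $u$ and $\tilde u$ are therefore bounded solutions of the same linear equation (5.2), so they coincide. Consequently
$$h_o=h+f^J+(\Gamma_o-\Gamma)\,U_J[h_o;X+Y].\tag{7.2}$$
This says exactly that $u$ solves the equation of scale $J+1$. The identity $u=\tilde u$ also proves (D).

By Lemma 5.3, the terms $w_1(0)v$ and $w_2(0)v^{\otimes2}$ vanish. As $v=Pv$, we obtain $\mathcal LW=\Pi(M\hat W[Hh]-K\dot Nv)$. Hence
$$W'\equiv\Pi\big(S-K\dot Nu+K(G'h)^{\otimes2}\big),$$
which is (5.3) for $N+\dot N$.

*Galilean covariance.* Consider any real divergence-free solution $h_o$ of (7.2) with frequencies at most $2L$ and old norm less than $\rho$. By (5.2) and (5.3), the stress $-K(G_oh_o)^{\otimes2}+M\hat W[h_o]$ is a fixed point of $\Phi$ of norm at most $C_L\rho^2$. Thus (7.2) has only one such solution.

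By (5.4) at scale $J$, the force $\Lambda V+h_o^V$ solves (7.2) for the data $(V+h^V;X^V)$. Its old norm is at most $|V|/\lambda+\rho/4<\rho$. This proves (5.4) at scale $J+1$. ∎

## 8 Flow of the viscosity

### 8.1 One-loop formula

Let $\langle\cdot\rangle$ denote the average over $k\in S^2$. For $p\in\mathbb R^3$ and $e,e'\perp p$ set
$$\Sigma:=\tfrac12(e'\otimes p+p\otimes e'),\quad\mathsf E_t(k):=e^{-tA(k)}P(k),\quad\mathsf Y:=\int_0^\infty\mathsf E_t^T\Sigma\,\mathsf E_t\,dt,\quad\mathsf Z:=\int_0^\infty\mathsf E_t\mathsf E_t^T\,dt.$$
We write $\partial_p:=p\cdot\nabla_k$.

**Definition 8.1.** For elliptic $A\in\mathcal B$, the element $\mathcal F(A)\in\mathcal B$ is given by
$$e'\cdot\mathcal F(A)(p)\,e:=10\,\Big\langle\operatorname{tr}\big[\big((e\cdot k)\,\partial_p\mathsf Y+2\,\mathsf Y\,e\otimes p\big)\mathsf Z\big]\Big\rangle.$$

The matrices $\mathsf Y$ and $\mathsf Z$ solve $A^T\mathsf Y+\mathsf YA=P\Sigma P$ and $A\mathsf Z+\mathsf ZA^T=P$. Hence $\mathcal F$ is smooth and $\mathcal F(\bar\nu A)=\bar\nu^{-2}\mathcal F(A)$. The trace is homogeneous of degree $-4$ in $k$.

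In the next statement viscosities are in the original units, and $\nu_J:=\nu(L^{-J})$.

**Lemma 8.2.** *Let $(A_J,W_J)$ represent scale $J$, with $|||W_J|||\le1$ and $\|A_J-\nu_JA_\star\|\le\nu_J/4$. The next $r$ paths can be chosen so that Theorem 7.1 applies $r$ times and*
$$\|A_{J+r}-A_J-\gamma\,\mathcal F(A_J)\|\le\frac\gamma{\nu_J^2}\Big(\frac{C_0}Q+\frac{C_R}r+C_r\sqrt\varepsilon\Big),\qquad\gamma:=\frac{\nu_{J+r}^3-\nu_J^3}3.$$

*Proof.* We have $\nu(\kappa)\kappa^{2\varepsilon/3}\in[\Theta^{-1},\Theta]$. Together with (7.1), this shows that the viscosities remain admissible during the $r$ steps. The units of viscosity at these scales differ from one another by at most a factor four. Since $\gamma/\nu_J^3\asymp\varepsilon r\log L$, errors of size $C_R\varepsilon+C_r\varepsilon^{3/2}$ in these units are acceptable.

*Comparison flow.* Consider also the equations (5.1) with bare viscosity $A_J$ and with $F_J$ replaced by zero. Lemma 5.2 and Theorem 7.1 give representing pairs $(\tilde A_{J+i},\tilde W_{J+i})$ with $\tilde A_J=A_J$. At each step choose $\alpha$ good for $W$, $\tilde W$ and their difference.

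From the second step on, the two constructions involve the same forces, because $F_J$ lies outside the support of $\Pi(p/L)$. Let $\Delta_i:=|||W_{J+i}-\tilde W_{J+i}|||$. By (7.1) and Theorem 7.1(B),
$$\Delta_0,\Delta_1\le2,\qquad\Delta_{i+1}\le\tfrac12\Delta_i+C_Rr\varepsilon\quad(i\ge1).$$
Thus $\sum_{i<r}\Delta_i\le C_0$ for small $\varepsilon$. By the linearity of $W\mapsto\dot A$,
$$\|A_{J+r}-\tilde A_{J+r}\|\le C_R\,\varepsilon,$$
with a constant independent of $r$. It remains to compute $\tilde A_{J+r}=A_J-P\nabla\cdot\tilde N$.

*Reduction to the mean stress.* Work at scale $J+r$. The solution of the comparison equation has norm at most $C_r\rho$. It therefore coincides with the series obtained from (5.1) by Picard iteration.

Take $h$ proportional to $(A_J+\Gamma)(p)\,e\,e^{ip\cdot x}+\text{c.c.}$, with $e\perp p$. In (5.3), retain the part linear in $h$ with frequency $p$ and trivial label, and average it over a block. This gives
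$$\varrho(p)e-\tilde N(p)\,\bar u(p)e=w^\circ(p)(A_J+\Gamma)(p)e.$$
Here $\varrho$, $\bar u$ and $w^\circ$ come from $-u\otimes u$, $u$ and $\tilde W_{J+r}$, respectively. We have $\bar u(0)=1$ and $|w^\circ|\le R\rho^2$. Differentiating along rays at $p=0$ yields
$$\|\tilde N-\varrho^{(1)}P\|_{C^{1,1}(S^2)}\le C_R\,\varepsilon.$$
Up to $C_r\varepsilon^{3/2}$, the symbol $\Pi\varrho$ is given by the Picard terms that contain exactly two kicks.

*Second order.* Two kicks have trivial total label only if they have opposite wave vectors and equal times. Since $t_{k,1}\ne t_{k,2}$, they are then complex conjugates, and their phases cancel. Kicks with $|k|\le2$ contribute at most $C_L\varepsilon$ to the tangent, and their contribution to the sum below is of the same order. For all other kicks $\Gamma$ vanishes near $k$.

A unit kick at time zero produces $\xi_t=\mathsf E_t(k)e_{k,\sigma}$. Its interaction with $e\,e^{ip\cdot x}$ produces the mode $-i\zeta_t$ at frequency $k+p$, where
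$$\zeta_t=\int_0^t\mathsf E_{t-s}(k+p)\big[(e\cdot k)\,\xi_s+(p\cdot\xi_s)\,e\big]\,ds.$$
The pair contributes $i\int_0^\infty(\xi_t\otimes\zeta_t+\zeta_t\otimes\xi_t)\,dt$ to $\varrho(p)e$. The only other Picard term contains the divergence of a constant and vanishes.

The contribution to $e'\cdot(\tilde A_{J+r}-A_J)(p)e$ is therefore $2\int_0^\infty\xi_t\cdot\Sigma\,\zeta^{(1)}_t\,dt$, where
$$\zeta_t^{(1)}=\int_0^t\big[(e\cdot k)\,\partial_p\mathsf E_{t-s}+\mathsf E_{t-s}\,e\otimes p\big]\xi_s\,ds.$$
Write $\xi_t=\mathsf E_{t-s}\xi_s$ and sum over $\sigma$. The result is the trace in Definition 8.1.

In the original units this trace is summed over $k$ with the weights $a_k^2/T_j$. It is Lipschitz on each shell, so the Riemann sum has relative error at most $C_0/Q$. The corresponding integral is
$$\frac{4\pi D}{10}\int_{L^{-J-r}}^{L^{-J}}\kappa^{-1-2\varepsilon}\,d\kappa\ \mathcal F(A_J)=\gamma\,\mathcal F(A_J).\qquad∎$$

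### 8.2 Stability of the fixed point

**Lemma 8.3.** *We have $\mathcal F(A_\star)=A_\star$. The derivative $\mathcal T$ of $\mathcal F$ at $A_\star$ has finite rank, and its non-zero eigenvalues are*
$$-2,\qquad-\tfrac13,\qquad\tfrac16(-1\pm i\sqrt{11}),\qquad\tfrac17,\qquad-\tfrac{10}{21},\qquad\tfrac79.$$
*In particular, the spectrum of $\mathcal T-1$ lies in the open left half-plane.*

*Proof.* At $A_\star$ we have $\mathsf Y=P\Sigma P/(2|k|^2)$ and $\mathsf Z=P/(2|k|^2)$. On the unit sphere,
$$P(\partial_p\mathsf Y)P=-3(p\cdot k)\mathsf Y-\tfrac12(e'\cdot k)\,Pp\otimes Pp.$$
For $g$ homogeneous of degree $-2$, integration by parts gives $\langle(e\cdot k)\partial_pg\rangle=\langle(e\cdot k)(p\cdot k)g\rangle$. For unit vectors $p$ and $e=e'$ we find
$$e\cdot\mathcal F(A_\star)(p)e=5\big\langle(e\cdot k)(p\cdot k)\operatorname{tr}\mathsf Y+2\operatorname{tr}(\mathsf Y\,e\otimes p)\big\rangle=5\big(-\tfrac1{30}+\tfrac7{30}\big)=1.$$
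By isotropy, $\mathcal F(A_\star)=A_\star$.

Let $B\in\mathcal B$ have symmetric part $B_s$. On the sphere, the variations of $\mathsf Y$ and $\mathsf Z$ in the direction $B$ are $-\frac12(B^T\mathsf Y+\mathsf YB)$ and $-\frac12B_s$. The same integration by parts gives
$$e'\cdot(\mathcal TB)(p)e=-5\Big\langle\operatorname{tr}\big[\big((e\cdot k)(\partial_p+p\cdot k)\mathsf Y+2\mathsf Y\,e\otimes p\big)B_s\big]+\operatorname{tr}\big[(B^T\mathsf Y+\mathsf YB)\,e\otimes p\big]\Big\rangle.$$

Take $p=(0,0,1)$ and $k=(s\cos\phi,s\sin\phi,\mu)$ with $s^2=1-\mu^2$. In the polar and azimuthal basis of $k^\perp$, write
$$B=\begin{pmatrix}b_0+b_1&b_2+b_3\\b_2-b_3&b_0-b_1\end{pmatrix}.$$
In this basis $Pp=(-s,0)$ and $Pe=(\mu e_{\rm rad},e_\phi)$, where $e_{\rm rad},e_\phi$ are the radial and azimuthal components of $e$ in the horizontal plane. Substitution gives
$$(\mathcal TB)(p)=-\tfrac54\langle s^2B^\sharp\rangle,\tag{8.1}$$
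where, in the radial and azimuthal basis, $B^\sharp$ has the components
$$b_0^\sharp=(7\mu^2+1)b_0+7\mu^2b_1,\qquad b_1^\sharp=(7\mu^2-3)b_0+(7\mu^2-2)b_1,$$
$$b_2^\sharp=5\mu b_2,\qquad b_3^\sharp=\mu(2b_3-3b_2).$$

The operator $\mathcal T$ commutes with rotations. Its values are determined by tensors of rank four, so only angular momenta $n\le4$ matter.

For a spherical harmonic $\varphi$ of degree $n$, let $\mathcal D\varphi$ be twice its trace-free Hessian on the sphere. Let $\mathsf J$ be the rotation of $k^\perp$ by a right angle. The even fields of angular momentum $n$ are spanned by $(\varphi P,\mathcal D\varphi)$ for even $n$ and by $(\varphi\mathsf J,\mathsf J\mathcal D\varphi)$ for odd $n$. The second field vanishes for $n\le1$. By Schur's lemma, $\mathcal T$ acts on each pair by a matrix $(t_{ab})$ that depends only on $n$.

Let $P_n$ be the Legendre polynomial and $q:=P_n''$. For $\varphi=P_n(\mu)$, the field $\mathcal D\varphi$ has $(b_1,b_2)=(s^2q,0)$. For $\varphi=s^2q\cos2\phi$ it has $(b_1,b_2)=(q_1\cos2\phi,-q_2\sin2\phi)$, where
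$$q_1=2(1+\mu^2)q-4s^2\mu q'+s^4q'',\qquad q_2=4\mu q-4s^2q'.$$
For $\varphi=s^2q\sin2\phi$, the field $\mathsf J\mathcal D\varphi$ has the same form up to sign, with $q_1$ and $q_2$ interchanged.

Insert these fields in (8.1). For even $n$ we obtain
$$t_{11}=-\tfrac54\langle s^2(7\mu^2+1)P_n\rangle,\qquad t_{12}=-\tfrac{35}4\langle s^4\mu^2q\rangle,$$
$$t_{21}=-\frac{5\,\langle s^4(7\mu^2-3)q\rangle}{32\,q(1)},\qquad t_{22}=-\frac{5\,\langle s^2((7\mu^2-2)q_1+5\mu q_2)\rangle}{32\,q(1)}.$$
For odd $n$ we obtain $t_{11}=-\frac52\langle s^2\mu P_n\rangle$ and $t_{21}=0$, and $t_{22}$ is given by the same formula with $q_1$ and $q_2$ interchanged. Using $\langle\mu^{2m}\rangle=1/(2m+1)$ gives the following values.

| $n$ | $t_{11}$ | $t_{22}$ | $t_{12}t_{21}$ | eigenvalues |
|---|---|---|---|---|
| 0 | $-2$ | | | $-2$ |
| 1 | $-1/3$ | | | $-1/3$ |
| 2 | $0$ | $-1/3$ | $(-2)(1/6)$ | $(-1\pm i\sqrt{11})/6$ |
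| 3 | $1/7$ | $-10/21$ | $0$ | $1/7,\ -10/21$ |
| 4 | $2/9$ | $5/9$ | $(-20/3)(-1/54)$ | $0,\ 7/9$ |

This proves the lemma. ∎

### 8.3 Uniform bounds

**Theorem 8.4.** *Let $\beta>0$. For every sufficiently large $Q$ one can choose $L,R,r$ such that the following holds for all small $\varepsilon$. There are paths $Y_J$ and pairs $(A_J,W_J)$ representing every scale $J$, related by Theorem 7.1, with*
$$|||W_J|||\le1,\qquad\|A_J-\nu_JA_\star\|\le\beta\nu_J.$$

*Proof.* Start with Lemma 5.2, so that $A_0=\nu A_\star$, and apply Lemma 8.2 for $J=0,r,2r,\dots$. We check inductively that its hypothesis holds.

Put $B_J:=A_J/\nu_J-A_\star$ and $\omega:=\gamma/\nu_J^3\le C_r\varepsilon$. Then $\nu_{J+r}=\nu_J(1+3\omega)^{1/3}$, and Lemma 8.2 gives
$$\|B_{J+r}-B_J-\omega(\mathcal T-1)B_J\|\le\omega\Big(C_0\|B_J\|^2+\frac{C_0}Q+\frac{C_R}r+C_r\sqrt\varepsilon\Big).$$

By Lemma 8.3, for small $c_0>0$ the norm
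$$\|B\|_*:=\sup_{t\ge0}e^{2c_0t}\|e^{t(\mathcal T-1)}B\|$$
is equivalent to $\|B\|$. In this norm, $1+\omega(\mathcal T-1)$ has operator norm at most $1-c_0\omega$ for small $\omega$.

Fix a sufficiently small radius. The $\|\cdot\|_*$-ball of that radius is invariant, provided $Q$ and then $r$ are large and $\varepsilon$ is small. Since $B_0=0$, the claim follows for multiples of $r$. In between, $B_J$ changes by at most $C_r\varepsilon$ by (7.1). ∎

## 9 Construction of the solution

*Proof of Theorem 3.3.* Apply Theorem 8.4 with $\beta$ small compared with $\delta$. In the original units, $Y_J$ vanishes on $[-T_{\ell J},T_{\ell J})$. Hence the sums
$$X_j:=\sum_{i>J}Y_i\quad\text{for }\ell J\le j<\ell(J+1),\qquad X^{(J)}:=\psi+\sum_{i\ge J}Y_i$$
are locally finite. By Lemma 6.2, the paths $X_j$ do not depend on $\nu$, $\vartheta$ or $\psi$. Moreover $X^{(J)}$ is a motion of scale $J$, and $F_J\circ X^{(J)}$ is the part of $f$ with $j<\ell J$.

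*Existence.* Let $u^{(I)}:=U_I[0;X^{(I)}]$ for $I\in\mathbb N$. By Theorem 7.1(C), for each $J\le I$ we can write
$$u^{(I)}=U_J[h_J^{(I)};X^{(J)}],\qquad\|h_J^{(I)}\|\le\rho/4.$$
The Lipschitz bound gives $\|h_0^{(I+1)}-h_0^{(I)}\|\le2^{-I}\rho$. Since $U_0$ is a series, $u^{(I)}$ converges in $\mathcal U$ to some $u$.

In the original units, the friction and the missing part of the force tend to zero. Hence $u$ solves (1.1). The force has bounded frequencies and bounded mass per unit time. Duhamel's formula then gives, half a derivative at a time, bounds on $\sum_p|p|^m|\hat u(t,p)|$ for every $m$. This proves (A).

*Approximation.* Fix $j$. For some $J$, the $j$-th shell lies in $2<|p|\le2L$ in the units of scale $J+1$. In these units $E_j\ge\varepsilon/C_L$. Theorem 7.1(D) holds for each $u^{(I)}$ with $I>J$, so
$$|u-(\partial_t+A_J)^{-1}f|_j^2\le C_L\rho^4\le C_R\,\varepsilon\,E_j.$$

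For $k\in\mathbb K_j$ let $\Omega_k:=\nu(|k|)|k|^2$. Then $\Omega_kT_j\ge Q/(4\Theta)$. By Theorem 8.4, on $k^\perp$ we have
$$|e^{-tA_J(k)}-e^{-t\Omega_k}|\le C_0\,\beta\,e^{-t\Omega_k/2}.$$
Each mode and polarization is kicked once per period. The average of $|(\partial_t+A_J)^{-1}f-u_{\rm lin}|_j^2$ over any interval of length $T_j$ is therefore at most $C_0\beta^2\mathcal E_j$, where
$$\mathcal E_j:=\sum_{k\in\mathbb K_j}\frac{a_k^2}{2\Omega_kT_j}=E_j\big(1+O(Q^{-1})\big).$$
This proves (B), with any prescribed constant in place of $\delta$.

*Energy.* The two polarizations of a mode are orthogonal. Earlier kicks change the response to the latest one by a relative amount $O(e^{-Q/(4\Theta)})$. Whatever the phases, the average of $|u_{\rm lin}|_j^2$ over an interval of length $T_j$ thus equals $\mathcal E_j(1+O(e^{-Q/(4\Theta)}))$. Part (C) follows from the triangle inequality. ∎

## List of symbols

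| Symbol | Meaning | Section |
|---|---|---|
| $\nu(\kappa)$, $E(\kappa)$, $z$ | Predicted viscosity, spectrum and dynamic exponent | 1 |
| $Q$, $\mathbb K_j$, $T_j$ | Resolution, forced modes and their period | 3.1 |
| $L$, $\Lambda$, $\lambda$ | Rescaling factors for length, time and velocity | 4.1 |
| $\Gamma$, $\Pi$, $K$ | Friction, frequency cutoff and regularizing kernel | 4.1 |
| $A$, $A_\star$, $G$ | Viscosity, isotropic viscosity and propagator | 4.2 |
| $X$, $n$, $\mathbf e_n$ | Motion, label and character | 4.3 |
| $N$, $W$ | Eddy stress and remainder of the effective stress | 5 |
| $\mathcal F$, $\mathcal T$ | One-loop map and its linearization | 8 |
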